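# Smoothing for every nonresonant web, and a counterexample to power decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\phi_1,\dots,\phi_k$ be real-analytic functions with pairwise independent gradients, with $k$ arbitrary. We prove that the form $\int\chi\prod_j f_j\circ\phi_j$ satisfies a smoothing inequality if and only if there is no nontrivial identity $\sum_j g_j\circ\phi_j=0$. The gain at frequency $\lambda$ is $\lambda^{-1/(\log\log\lambda)^C}$. This extends the weak continuity theorem of Joly, Métivier and Rauch to any number of factors. We also answer a question of Christ, Li, Tao and Thiele in the negative: a nondegenerate polynomial phase need not have power decay.

## 1. Introduction

The maximal theorem of Becker and Krause [BK] rests on a smoothing inequality: an average $\int\prod_j f_j(x+\gamma_j(t))\,dt$ along a monomial curve is small when one $f_j$ has high frequency. We determine which analytic configurations have this property.

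Let $\Omega\subset\mathbb R^d$ be open, $d\ge2$. A *web* is a tuple of smooth functions $\phi_1,\dots,\phi_k:\Omega\to\mathbb R$ whose gradients are nonzero and pairwise linearly independent at every point. An *abelian relation* is an identity $\sum_j g_j\circ\phi_j=0$ on some ball, with the $g_j$ analytic and not all constant. Such a relation obstructs smoothing, as the functions $f_j=e^{i\lambda g_j}$ show. We call a web *nonresonant* if at no point is there such an identity of formal power series.

**Theorem A.** *Let $\phi_1,\dots,\phi_k$ be a nonresonant web and $\chi\in C_c^\infty(\Omega)$. There is $C$ such that, if $\lambda\ge100$ and some $\widehat{f_i}$ vanishes on $(-\lambda,\lambda)$, then*
$$\Big|\int\prod_{j=1}^k f_j(\phi_j(x))\,\chi(x)\,dx\Big|\le C\lambda^{-1/(\log\log\lambda)^C}\prod_{j=1}^k\|f_j\|_\infty. \tag{1.1}$$

**Corollary B.** *For a real-analytic web the following are equivalent.*

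1. *There is no abelian relation.*
2. *Inequality (1.1) holds for every $\chi$.*
3. *Whenever $f_j^{(\nu)}\to f_j$ weak-star in $L^\infty(\mathbb R)$ for all $j$, the products $\prod_j f_j^{(\nu)}\circ\phi_j$ converge weak-star to $\prod_j f_j\circ\phi_j$.*

**Corollary C.** *Let $n\ge2$, and let $\gamma_1,\dots,\gamma_n$ be analytic on an open interval $J$, with $0,\gamma_1',\dots,\gamma_n'$ pairwise distinct at every point. The web $x,x+\gamma_1(t),\dots,x+\gamma_n(t)$ is nonresonant if and only if*

- *(a) $1,\gamma_1,\dots,\gamma_n$ are linearly independent, and*
- *(b) $1,e^{\zeta\gamma_1},\dots,e^{\zeta\gamma_n}$ are linearly independent for every $\zeta\in\mathbb C\setminus\{0\}$.*

*In that case, if $\chi\in C_c^\infty(J)$ and some $\widehat{f_i}$ vanishes on $(-\lambda,\lambda)$, then*
$$\Big\|\int\prod_{j=1}^n f_j(x+\gamma_j(t))\chi(t)\,dt\Big\|_{L^1(\mathbb R)}\le C\lambda^{-1/(\log\log\lambda)^C}\prod_{j=1}^n\|f_j\|_{L^n(\mathbb R)}.$$
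*If the $\gamma_j$ are polynomials, or linear combinations of arbitrary real powers of $t>0$, then (a) implies (b).*

### Previous results

The planar case $d=2$ is the most singular. The following was known there.

- **Three functions.** Bourgain [B] treated $(x,x+t,x+t^2)$. Joly, Métivier and Rauch [JMR] proved weak continuity. Christ [C1] and Christ–Zhou [CZ] proved power gains for analytic webs.
- **Four functions.** Christ [C2] proved a power gain under three auxiliary hypotheses, and predicted that they can be omitted. Hu and Lie [HL] treated power curves.
- **Five or more functions.** Krause–Mirek–Peluse–Wright [KMPW] and Kosz–Mirek–Peluse–Wan–Wright [KMPWW] proved power gains for polynomial curves with distinct degrees. The inequality of [KMPWW] is the input to [BK] and to the recent singular integral theorems [GLZ, DFR].

To my knowledge, for $k\ge5$ even weak continuity was known only for configurations that are polynomial in suitable coordinates. Theorem A holds for all $k$ and needs no algebraic structure, translation invariance or auxiliary hypothesis.

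Theorem A has two limitations. Its gain falls short of a fixed power, so the results above give a better rate where they apply. It also concerns a fixed web, so it does not give the uniformity over anisotropic rescalings used in [BK].

### Failure of power decay

Given linear surjections $\pi_j$, a polynomial $P$ is *nondegenerate* if it is not a sum of polynomials $p_j\circ\pi_j$. Christ, Li, Tao and Thiele [CLTT] asked whether nondegeneracy implies
$$\Big|\int e^{i\lambda P}\chi\prod_j f_j\circ\pi_j\Big|\lesssim\lambda^{-c}\prod_j\|f_j\|_\infty\quad\text{for some }c>0.$$
Special cases are proved in [CLTT, C4, CO]. In general the answer is no.

**Theorem D.** *Let $\theta\in\mathbb R$ be transcendental. On $\mathbb R^4$ put*
$$\pi_1=(x_1,y_1),\quad\pi_2=(x_2,y_2),\quad\pi_3=\pi_1+\pi_2,\quad\pi_4=\pi_1+\theta\pi_2,\quad P=x_1y_2.$$
*Then $P$ is nondegenerate. Yet for every nonzero $\chi\ge0$ in $C_c^\infty(\mathbb R^4)$ there are arbitrarily large $\lambda$ and functions with $|f_j|=1$ such that*
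$$\Big|\int e^{i\lambda P}\chi\prod_{j=1}^4f_j\circ\pi_j\Big|\ge\exp\big(-C\sqrt{\log\lambda}\big).$$

The proof, in Section 8, is independent of the rest of the paper.

### Method

We prove a local independence property (I) and a sublevel set estimate (S) together, by induction on $k$.

Independence of any $k-1$ of the functions reduces (I) to (S). This step is in the spirit of Host's theorem on pairwise independent joinings [H] and the structured/uniform decomposition of [CDR]. A similar induction appears, for product distributions, in [BKLM].

The main step proves (S). We show that independence forces measurable approximate solutions of a linear functional equation to be differentiable, even on very sparse sets. The solutions are first shown to be locally almost additive, using the Balog–Szemerédi–Gowers theorem as in [G]. Independence then shows that the scalars commuting with them are closed under sums and products, so they are locally linear. This use of ring structure is borrowed from sum-product theory [BKT].

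## 2. Conventions and the induction

Throughout, $X$ is a compact subset of $\Omega$, which may be enlarged slightly from line to line. Constants depend on the web and on $X$, and all averaging radii are small in terms of $X$. We extend the $\phi_j$ from a neighbourhood of $X$ to compactly supported smooth functions. All sets and functions are measurable. After discarding null sets, subsets of $X$ are $\sigma$-compact, so their images are measurable too.

The parameter $M$ is always large, and $\Lambda=\log\log M$. We write
$$M^*\quad\text{for a quantity of the form }M^{\Lambda^C},$$
where $C$ may change from line to line. In a hypothesis, $C$ is taken sufficiently large. The symbols $K^*$ and $N^*$ are defined likewise from $K$ and $N$. Both $(M^*)^*$ and $(M^*)^{\Lambda^C}$ are again at most $M^*$.

Let $Q(x,r)=x+[-r,r]^d$, and let $\mathcal A_rF(x)$ be the average of $F$ over $Q(x,r)$. An *$s$-cell* is an interval $[ms,(m+1)s)$ with $m\in\mathbb Z$, and $\mathsf E_s$ denotes averaging over $s$-cells. Since $\phi_j$ is a submersion,
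$$|X\cap\phi_j^{-1}A|\lesssim|A|,\qquad|Q(x,r)\cap\phi_j^{-1}A|\lesssim r^{d-1}|A|. \tag{2.1}$$
If $\int\kappa=1$, then
$$\mathcal A_rF=\mathcal A_r(\kappa*F)+O\Big(r^{-1}\|F\|_\infty\int|v||\kappa(v)|\,dv\Big). \tag{2.2}$$
We also use Bohr's inequality: a bounded function $f$ whose spectrum avoids $(-\lambda,\lambda)$ has a primitive of size $O(\|f\|_\infty/\lambda)$. Finally, $S_\lambda$ is a smooth Fourier cutoff supported in $(-\lambda,\lambda)$ and equal to $1$ on $[-\lambda/2,\lambda/2]$.

**Theorem 1.** *Every nonresonant web has the following properties on every $X$.*

**(I)** *If $s\le r/M^*$ and $|f_j|\le1$, then*
$$\Big\|\mathcal A_r\Big(\prod_jf_j\circ\phi_j-\prod_j(\mathsf E_sf_j)\circ\phi_j\Big)\Big\|_{L^1(X)}\le\frac1M.$$

**(S)** *If $\varepsilon\le1/M^*$ and $u_j:\mathbb R\to[-1,1]$, then*
$$\Big|\Big\{x\in X:\ \Big|\sum_ju_j(\phi_j(x))\nabla\phi_j(x)\Big|\le\varepsilon,\ \ \max_j|u_j(\phi_j(x))|\ge\tfrac1{10}\Big\}\Big|\le\frac1M.$$

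For $k=1$, (S) is trivial. Property (I) follows from the divergence theorem, because $f-\mathsf E_sf$ has a primitive of size $O(s)$. Subwebs of nonresonant webs are nonresonant. So we assume from now on that $k\ge2$ and that every proper subweb satisfies (I).

Nonresonance enters through the next lemma. For numbers $\xi=(\xi_{j,l})_{l\ge1}$, let $D^m(x,\xi)$ be the $m$-th derivative tensor at $x$ of $\sum_jg_j\circ\phi_j$, where $g_j^{(l)}(\phi_j(x))=\xi_{j,l}$. Thus
$$D^m(x,\xi)=\sum_j\xi_{j,m}\nabla\phi_j(x)^{\otimes m}+(\text{terms linear in }\xi_{j,l},\ l<m).$$

**Lemma 2** (compare [C2]). *For a nonresonant web there is $m_0$ such that*
$$\max_j|\xi_{j,1}|\lesssim\sum_{m\le m_0}|D^m(x,\xi)|\qquad(x\in X).$$
*An analytic web without abelian relations is nonresonant.*

*Proof.* For $m\ge k$ the tensors $\nabla\phi_j^{\otimes m}$ are linearly independent. Indeed, to isolate the $j$-th, evaluate on vectors not annihilated by $\nabla\phi_j$, including for each $i\neq j$ one annihilated by $\nabla\phi_i$.

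Let $V_m(x)$ be the space of $m$-jets with $D^1=\dots=D^m=0$. Truncation $V_{m+1}(x)\to V_m(x)$ is then injective for $m\ge k$, and hence eventually bijective. If there is no formal relation at $x$, it follows that $V_m(x)=0$ for some $m\ge k$. This condition is open in $x$ and persists as $m$ grows. Compactness gives the inequality.

Given a formal relation for an analytic web, solve $D^{k+1}=0$ for the top-order terms. This shows that $\xi=(g_j^{(l)}\circ\phi_j)_{l\le k}$ formally satisfies a linear system $\partial_\nu\xi=A_\nu(x)\xi$, $1\le\nu\le d$, with analytic coefficients. Formal solutions of such a system converge, by the method of majorants. ∎

## 3. The sublevel estimate implies independence

Assume (S) for the whole web.

**Claim.** *Suppose $|f_j|\le1$, all spectra lie in $[-\lambda,\lambda]$, and one of them avoids $(-\lambda/4,\lambda/4)$. If $r\lambda\ge M^*$, then $\|\mathcal A_r\prod_jf_j\circ\phi_j\|_{L^1(X)}\lesssim1/M$.*

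*Proof.* Let $C_0$ be a large constant and $\tau=M^{-2}$. Choose an integer $K$ with $M\le K\le M^*$, so large that the sets in (S) with $\varepsilon=2C_0/K$ have measure at most $\tau^k/M$. Put
$$w=K/\lambda,\qquad s=K^{3k}w,\qquad r'=K^*s,$$
so that (I) holds for proper subwebs at the scales $r',s$ with error $K^{-3k}$. The hypothesis on $r\lambda$ ensures $r'\le r/K$ and $\lambda w^2\le K^{-3k}$. By (2.2) we may replace $r$ by $r'$. In particular $Kr\le1$.

Take $\psi\in C_c^\infty(-1,1)$ with $\sum_m\psi(\cdot-m)=1$. Write $f_j=\sum_{|m|\le K}f_{j,m}$, where $\widehat{f_{j,m}}(\xi)=\psi(w\xi-m)\widehat{f_j}(\xi)$. The numbers $f_{j,m}(y)$ are Fourier coefficients of the periodization of $z\mapsto f_j(y-wz)\check\psi(z)$. Hence
$$\sum_m|f_{j,m}|^2\lesssim1. \tag{3.1}$$

Call $m$ *heavy* for $f_j$ on an $s$-cell if $\mathsf E_s|f_{j,m}|^2>\tau$ there, and *light* otherwise. This splits $f_j$ into a heavy part and a light part. By telescoping, it suffices to treat products $\prod_jg_j\circ\phi_j$ in which each $g_j$ is $f_j$ or one of its two parts, and either some factor is light or all are heavy. Write $g_j=\sum_mg_{j,m}$, where $g_{j,m}$ is $f_{j,m}$ restricted to a union of $s$-cells. Define
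$$\mathcal R_x=\Big\{\mathbf m:\ \Big|\sum_jm_j\nabla\phi_j(x)\Big|\le C_0\Big\}.$$

*Tuples outside $\mathcal R_x$.* If $\mathbf m\notin\mathcal R_x$ and $z\in Q(x,r)$, then
$$v\mapsto\prod_jf_{j,m_j}(\phi_j(z)+\nabla\phi_j(z)\cdot v)$$
has spectrum outside the ball of radius $1/w$. It is therefore annihilated by a Schwartz kernel of width $w$ and integral $1$ with spectrum in that ball. Linearizing the $\phi_j$ costs $O(\lambda w^2)$. Freezing the cell restrictions costs $O(w/s)$ on average over $z$, by (2.1). So (2.2) gives $\mathcal A_r(\prod_jg_{j,m_j}\circ\phi_j)(x)=O(K^{-3k})$. These $O(K^k)$ terms are negligible.

*A light factor.* Relabel so that $g_1$ is light. By Cauchy–Schwarz and (3.1), the square of the contribution of $\mathcal R_x$ is at most a constant times
$$\sum_{m_k}\mathcal A_r\Big|\sum_{(m_1,\dots,m_{k-1}):\ \mathbf m\in\mathcal R_x}\ \prod_{j<k}g_{j,m_j}\circ\phi_j\Big|^2(x).$$
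Expand the square, and apply (I) for $\phi_1,\dots,\phi_{k-1}$ to the functions $g_{j,m}\overline{g_{j,m'}}$. The errors, summed over all pairs of tuples, are $O(K^{-k})$ in $L^1(X)$. If $|m-m'|\ge3$, Bohr's inequality gives $\mathsf E_s(g_{j,m}\overline{g_{j,m'}})=O(w/s)$, so those terms also total $O(K^{-k})$. By Cauchy–Schwarz, the remaining terms are
$$\lesssim\mathcal A_r\Big(\sum_{\mathbf m\in\mathcal R_x}\prod_{j<k}(\mathsf E_s|g_{j,m_j}|^2)\circ\phi_j\Big)(x).$$
Given $m_2,\dots,m_{k-1}$, there are $O(1)$ choices of $(m_1,m_k)$, because $\nabla\phi_1$ and $\nabla\phi_k$ are independent. By lightness and (3.1), the last display is $O(\tau)$. The contribution is therefore $O(1/M)$.

*All factors heavy.* Each cell has $O(1/\tau)$ heavy indices. List the corresponding values $m/K$ by $O(1/\tau)$ step functions $u_{j,a}$. The contribution of $\mathcal R_x$, integrated in $x$, is at most a constant times the total measure of $O(\tau^{-k})$ sets as in (S) with $\varepsilon=2C_0/K$. The spectral gap supplies the lower bound $1/10$. This contribution is also $O(1/M)$. ∎

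To deduce (I), it suffices by telescoping to bound $\mathcal A_r\prod_jf_j\circ\phi_j$ when $|f_j|\le2$ and, say, $\mathsf E_sf_1=0$. Put $L=r/s$ and $\lambda_i=2^iL^{1/2}/r$. Then $S_{\lambda_0}f_1=O(\lambda_0s)=O(L^{-1/2})$. Each difference
$$\prod_j(S_{\lambda_i}f_j)\circ\phi_j-\prod_j(S_{\lambda_{i-1}}f_j)\circ\phi_j$$
is a sum of $k$ terms covered by the Claim. If $L\ge M^*$, then $2^iL^{1/2}\ge(i^2M^2)^*$ for every $i\ge1$. So the $i$-th difference contributes $O(i^{-2}M^{-2})$, and summing proves (I).

It remains to prove (S).

## 4. Functions with few values

In Sections 4 and 5, and in Proposition 7, $\phi_1,\dots,\phi_n$ is any web satisfying (I).

Let $\mathcal N_\rho(g;A)$ be the least number of intervals of length $\rho$ that cover $g(A)$. We call it the number of *values of $g$ on $A$ at precision $\rho$*. Note that $\mathcal N_\rho(g+g';A)\le2\mathcal N_\rho(g;A)\mathcal N_\rho(g';A)$.

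**Lemma 3.** *Let $E\subset X$, let $N$ be large, and let $s\le r/N^*$. Suppose that:*

- *$\mathcal N_\rho(g_j;\phi_j(E)\cap I)\le N$ for every $j$ and every interval $I$ of length $r$;*
- *for every cube $Q$ of side $2r$ there are constants $b_j$, with $|b_j|\approx1$, such that $\mathcal N_\rho(\sum_jb_jg_j\circ\phi_j;E\cap Q)\le H$.*

*Call $y\in\phi_j(E)$ rare if the points $y'\in\phi_j(E)$ in its $s$-cell with $\lfloor g_j(y')/\rho\rfloor=\lfloor g_j(y)/\rho\rfloor$ have measure less than $\tau s$. Then for each $j$,*
$$|\{x\in E:\phi_j(x)\text{ is rare}\}|\le CH\tau\,|E+Q(0,r)|+1/N.$$

The points of an $s$-cell that are not rare carry at most $1/\tau$ values of $\lfloor g_j/\rho\rfloor$. So passing to a smaller scale reduces the number of values to a bound that does not depend on $N$.

*Proof.* Take $j=1$. Partition each $\phi_i(E)$ into $O(N)$ sets $A_{i,l}$ with two properties. On each $r$-cell, $A_{i,l}$ is empty or a level set of $\lfloor g_i/\rho\rfloor$. Also, $A_{i,l}$ meets only $r$-cells from one residue class modulo a large constant. Then $\lfloor g_i/\rho\rfloor$ is constant on $A_{i,l}\cap\phi_i(Q(x,r))$.

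Replace each $A_{1,l}$ by its set of rare points, so that $\mathsf E_s1_{A_{1,l}}\le\tau$. Let $E'$ be the set to be estimated. Let $T_x$ be the set of tuples $(l_1,\dots,l_n)$ that occur at points of $E'\cap Q(x,r)$. By the second hypothesis, for given $l_2,\dots,l_n$ there are only $O(H)$ possible $l_1$. We have
$$|E'|=\int\mathcal A_r1_{E'}\le\int_{E+Q(0,r)}\sum_{\mathbf l\in T_x}\mathcal A_r\Big(\prod_i1_{A_{i,l_i}}\circ\phi_i\Big)(x)\,dx.$$
Apply (I), with error $N^{-n-2}$, to each of the $O(N^n)$ tuples. Since $\sum_l\mathsf E_s1_{A_{i,l}}\le1$, the resulting integrand is $O(H\tau)$. ∎

Call $c:\mathbb R^e\to\mathbb R$ *$N$-additive* if its *defects* $c(h+h')-c(h)-c(h')$ take at most $N$ values.

**Lemma 4.** *(a) Let $c$ be $N$-additive, and let $A$ have density at least $\tau$ in a cube of side $\ell$. Then for every cube $Q$ of side at most $4\ell$,*
$$\mathcal N_\rho(c;Q)\lesssim N^2\tau^{-1}\mathcal N_\rho(c;A)^2.$$

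*(b) Let $A\subset\{0,\dots,W-1\}$ and $N\ge2$. Suppose the graph of $U:A\to\mathbb Z$ contains at least $W^3/N$ additive quadruples. Then there is an $N^C$-additive function $c$ on $\mathbb R$, constant on $1$-cells and bounded by $\max U-\min U$, such that $U-c$ is constant on at least $W/N^C$ points of $A$.*

*Proof.* (a) A maximal disjoint family of translates $t+A$ with $t\in Q$ has $O(1/\tau)$ members. Every $h\in Q$ equals $t+a-a'$ for one of these $t$ and some $a,a'\in A$. Then $c(h)=c(t)+c(a)-c(a')$ up to two defects.

(b) The Balog–Szemerédi–Gowers theorem and the Plünnecke–Ruzsa inequality [TV] give a subset $\Gamma$ of the graph with $|\Gamma|\ge W/N^C$ and $|4\Gamma-3\Gamma|\le N^CW$. Each vertical line contains at most $N^C$ points of $3\Gamma-3\Gamma$, because their sums with the points of $\Gamma$ are all distinct.

Let $A_1$ be the projection of $\Gamma$. As in (a), write each $h\in\{0,\dots,W-1\}$ as $t+a-a'$, with $a,a'\in A_1$ and $t$ in a set $T$ of size at most $N^C$. Put $c(h)=U(a)-U(a')$, and extend by $c(h)=c(\lfloor h\rfloor\bmod W)$.

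Each defect is the ordinate of a point of $3\Gamma-3\Gamma$ with abscissa in $T+T-T+\{0,1\}-\{0,W\}$. So $c$ is $N^C$-additive. For $h,a_0\in A_1$, the number $U(h)-U(a_0)-c(h)$ is the ordinate of a point of $2\Gamma-2\Gamma$ with abscissa in $T-a_0$. Fix $a_0$ and apply the pigeonhole principle. ∎

## 5. Approximate solutions are locally affine

Say that $g$ is *$(N,\eta)$-affine* on $A$ if $A$ splits into at most $N$ pieces, on each of which $g$ is within $\eta$ of an affine function. The gradients of these affine functions are the *slopes*.

**Proposition 5.** *Let $M\le K\le\exp((\log M)^2)$, $L\ge K^*$, $r\le L^{-3}$ and $\eta=\rho/K$. Let $E\subset X$, and suppose that:*

1. *$\mathcal N_\rho(u_j;\phi_j(E)\cap I)\le M$ for every $j$ and every interval $I$ of length $r$;*
2. *for every cube $Q$ of side $Lr$ there are constants $|b_j|\approx1$ such that $G_Q=\sum_jb_ju_j\circ\phi_j$ is $(M,\eta)$-affine on $E\cap Q$, with slopes at most $\rho/r$.*

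*Then, after deleting measure at most $1/M$ from $E$, each $u_j$ is $(M^*,\eta)$-affine on $\phi_j(E)\cap I$ for every interval $I$ of length $r$, with slopes at most $M^*\rho/r$.*

The precision improves by the factor $K$, while the loss $M^*$ does not depend on $K$.

*Proof.* Call a set *large* if its measure is at least $M^{-C}$. It suffices to show that, if $|E|\ge1/M$, then the conclusion holds on a large subset. Indeed, the hypotheses pass to subsets, so $E$ can then be exhausted, up to measure $1/M$, by $M^C$ such subsets. We pass to large subsets a bounded number of times, keeping the name $E$.

**Step 1: discretization.** By pigeonholing we arrange the following.

- The $r$-cells meeting $\phi_j(E)$ lie in one residue class modulo a large constant. Hence all points of $E\cap Q(x,2r)$ have their $\phi_j$-images in the same $r$-cell.
- On the part of $\phi_j(E)$ in any $r$-cell, $u_j$ oscillates by at most $\rho$.
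- The set $E$ lies in cubes $Q$ of side $Lr$, separated by at least $3Lr$ in the maximum norm. On each $E\cap Q$, the function $G_Q$ is within $\eta$ of a single affine function, with slope $\mu_Q$ and $|\mu_Q|\le\rho/r$.

Apply Lemma 3 to the $u_j$ at scale $r/K$ and precision $\eta$, with $N=K^C$, $H=O(1)$ and $\tau=M^{-C}$. Take the cell length to be $s=r/W$, where $W$ is an integer with $K\le W\le K^*$. Delete the rare points and pigeonhole among the remaining values. Now $\lfloor u_j/\eta\rfloor$ has a single value $U_j(m)$ on the part of $\phi_j(E)$ in the $m$-th $s$-cell.

Replace $u_j$ by $\eta U_j(m)$ on each such occupied cell. This changes $u_j$ by at most $\eta$, which is harmless. We may assume $L\ge W$, so that $Lr^2\le s$.

**Step 2: almost additivity.** We pass to a large subset with the following property. For each $j$ and each occupied $r$-cell $I$, there is an $M^C$-additive function $c_{j,I}$, constant on $s$-cells and bounded by $2\rho$, such that
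$$u_j-c_{j,I}\ \text{ is constant on }\phi_j(E)\cap I. \tag{5.1}$$
We treat one $j$ at a time. First delete the preimages of those $s$-cells whose preimage in $E$ has measure less than $M^{-C}s$. After this, any collection of at least $M^{-C'}/s$ occupied cells has large preimage.

For $v\in Q(0,r)$ let $E_v=E\cap(E-v)$. By Cauchy–Schwarz, the average of $|E_v|$ is $\gtrsim|E|^2$. Split $E_v$ into $O(W^n)$ sets $E_{v,\mathbf h}$ according to the integers
$$h_i=\lfloor\phi_i(x+v)/s\rfloor-\lfloor\phi_i(x)/s\rfloor,\qquad1\le i\le n.$$
Since $Lr^2\le s$, the neighbourhoods $E_{v,\mathbf h}+Q(0,Lr)$ have bounded overlap as $\mathbf h$ varies.

On $\phi_i(E_{v,\mathbf h})$ put $g_i(y)=u_i(y+h_is)-u_i(y)$. Then $|g_i|\le2\rho$, and for $x\in E_{v,\mathbf h}\cap Q$,
$$\sum_ib_ig_i(\phi_i(x))=G_Q(x+v)-G_Q(x)=\mu_Q\cdot v+O(\eta).$$
Apply Lemma 3 to each $E_{v,\mathbf h}$ at scale $Lr$ and precision $\eta$, with cell length $r$, $N=W^C$ and $H=O(1)$. This is allowed because $L\ge K^*$. Summing over $\mathbf h$, the points of $E_v$ with rare $\phi_j$-image have measure $O(\tau+W^n/N)$. Take $\tau=M^{-C}$ small enough. Then the remaining pairs $(x,v)$ have measure at least $M^{-C}$, where the measure in $v$ is normalized.

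For such a pair, let $m$ and $m'$ index the $s$-cells of $\phi_j(x)$ and $\phi_j(x+v)$. The vector $(m'-m,U_j(m')-U_j(m))$ then has at least $\tau W$ representations as a difference of two points of the graph of $U_j$ over the same $r$-cell. By (2.1), each $(m,m')$ arises from a set of $(x,v)$ of measure $O(s/W)$. So these graphs contain at least $M^{-C}W^3/r$ additive quadruples in total.

There are $O(1/r)$ graphs, each with at most $W^3$ quadruples. Hence at least $M^{-C}/r$ of them have at least $M^{-C}W^3$ quadruples. Applying Lemma 4(b) to these selects at least $M^{-C}/s$ occupied $s$-cells. Restricting $E$ to their preimage gives (5.1).

**Step 3: an equation for commutators.** For $0\le t\le1$ define
$$c^t(h)=c(th)-tc(h).$$
Given $x\in E$, let $c_j=c_{j,I}$ for the cell $I\ni\phi_j(x)$, and let $b_j$ and $\mu_Q$ belong to the cube $Q\ni x$. The functions $c_j$ and $c_j^t$ are $M^C$-additive and take $O(1)$ values on $[-Cs,Cs]$. Since $r^2\le s$, for each such function $c$,
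$$c(\phi_j(x+v))-c(\phi_j(x))-c(\nabla\phi_j(x)\cdot v)\ \text{ takes at most }M^C\text{ values for }v\in Q(0,2r). \tag{5.2}$$

For a large set of $x\in E$, the set $E$ has density at least $M^{-C}$ in $Q(x,r)$. For such $x$, consider the $M^C$-additive function
$$\Psi(v)=\sum_jb_jc_j(\nabla\phi_j(x)\cdot v)-\mu_Q\cdot v.$$
By (5.1) and (5.2), it has at most $M^C$ values at precision $\eta$ on $(E-x)\cap Q(0,r)$. By Lemma 4(a), the same is true on all of $Q(0,2r)$. It is therefore also true of $\Psi(tv)-t\Psi(v)$, in which the linear term cancels. Restrict $E$ to these $x$. Using (5.2) again, we obtain for all $x\in E$ and $t\in[0,1]$
$$\mathcal N_\eta\Big(\sum_jb_jc_j^t\circ\phi_j;\,Q(x,2r)\Big)\le H=M^C. \tag{5.3}$$

**Step 4: sums and products of scalars.** Fix $\tau=M^{-C}$ with $H\tau$ much smaller than $|E|/M$. Let $N_0=M^C$ exceed the number of defects of each $c_j$. Let it also exceed the bound of Lemma 4(a) for $c_j^t$, when $A$ has density $\tau$ and $\mathcal N_\eta(c_j^t;A)=1$.

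For $\ell\le r$, call $x\in E$ *$(t,\ell)$-good* if $\mathcal N_\eta(c_j^t;J)\le N_0$ for every $j$ and every interval $J$ of length $\ell$. Every $x$ is $(0,r)$-good. Every $x$ is also $(\frac12,r)$-good, because $-2c^{1/2}(h)$ is a defect.

Suppose $t=t_1+t_2t_3\le1$ with $t_i\in[0,1]$. Let $E'$ be the set of points that are $(t_i,\ell)$-good for $i=1,2,3$. The identity
$$c^t(h)=c^{t_1}(h)+c^{t_2}(t_3h)+t_2c^{t_3}(h)+(\text{a defect of }c)$$
shows that, for $x\in E'$, each $c_j^t$ has $O(N_0^4)$ values at precision $\eta$ on intervals of length $\ell$.

Apply Lemma 3 to $E'$ at scale $\ell$, with $g_j=c_{j,I}^t$ on each $r$-cell $I$, and with $N=M^C$ sufficiently large. Its second hypothesis is (5.3). If no $\phi_j(x)$ is rare, then Lemma 4(a) restores the bound $N_0$. Therefore:

> All of $E'$, apart from measure $|E|/(5M)$, is $(t,\ell/M^*)$-good.

This statement can be iterated, because $N_0$ has not changed. Let $T_i=2^{-2^i}\mathbb Z\cap[0,1)$. Then
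$$T_0=\{0,\tfrac12\},\qquad2^{-2^i}\in T_i,\qquad T_{i+1}=T_i+2^{-2^i}T_i.$$
Let $q$ be least with $2^{2^q}\ge KW$. The upper bound on $K$ gives $q=O(\Lambda)$. Each $t\in T_q$ is built from $T_0$ by a ternary tree of depth $q$, using at most $3^q\le M$ operations. So for each $t\in T_q$, at least four fifths of $E$ is $(t,\ell)$-good, where now
$$\ell=r/(M^*)^q\ge r/M^*.$$
By Fubini's theorem, at least half of $E$ is $(t,\ell)$-good for at least half of the $t\in T_q$.

**Step 5: linearity.** Fix such an $x$, and let $c=c_j$. For each good $t$, independent uniform points $h,h'\in[0,\ell]$ satisfy $|c^t(h)-c^t(h')|\le\eta$ with probability at least $1/N_0$. Hence there are $h,h'$ with $\delta=h-h'\ge\ell/(10N_0)$ for which this holds for a proportion at least $1/(10N_0)$ of $T_q$. Put
$$\mu=\frac{c(h)-c(h')}{\delta},\qquad\text{so that}\quad|\mu|\le M^*\rho/r.$$
For these $t$, the number $\mu t\delta-c(t\delta)$ is within $\eta$ of a defect. Increasing $t$ by less than the spacing of $T_q$ changes $t\delta$ by less than $s$, and changes $\mu t\delta$ by $O(\eta)$. Thus $c(y)-\mu y$ has at most $M^C$ values at precision $\eta$ on a subset of $[0,r]$ of density at least $1/M^*$.

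By Lemma 4(a), it has at most $M^*$ values on every $r$-cell. Together with (5.1), this gives the conclusion on half of $E$. ∎

## 6. Differentiating the equation

Let $0<\beta\le1$. Say that $g$ is *$(M,\beta,\varepsilon)$-differentiable* on $A\subset\mathbb R^e$, with derivative $g'$, if $|g|,|g'|\le M$ on $A$ and the following holds for every $r\in[\varepsilon,1]$. The part of $A$ in any cube of side $r$ splits into at most $M$ pieces, and for $y,z$ in the same piece,
$$|g(z)-g(y)-g'(y)\cdot(z-y)|\le Mr^{1+\beta}.$$

With $M$ replaced by $M^C$, this property is preserved by sums, by multiplication by fixed smooth functions, and by composition with the $\phi_j$. The derivatives obey the usual rules. A function of size $O(\varepsilon^2)$ has the property with derivative $0$.

**Lemma 6.** *If $g$ is $(M,\beta,\varepsilon)$-differentiable on $E\subset X$ and $|g|\le\varepsilon^2$, then $|g'|\le M^5\varepsilon^\beta$ outside a set of measure $1/M$.*

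*Proof.* Use a grid of cubes of side $\varepsilon$. A piece containing a point with $|g'|>M^5\varepsilon^\beta$ lies in a slab of width $O(\varepsilon M^{-4})$. Such pieces have total measure $O(M^{-3})$. ∎

**Proposition 7.** *Fix $p\ge0$ and smooth functions $a_j$ that do not vanish on $X$. Let $\beta=\Lambda^{-p}$, $\varepsilon\ge\exp(-(\log M)^2)$ and $|u_j|\le M$. Suppose that $G=\sum_{j\le n}a_j\,u_j\circ\phi_j$ is $(M,\beta,\varepsilon)$-differentiable on $E\subset X$.*

*Then, after deleting measure at most $1/M$ from $E$, each $u_j$ is $(M^*,\alpha,\varepsilon)$-differentiable on $\phi_j(E)$, where $\alpha=\Lambda^{-C}$. The constants do not depend on $\varepsilon$.*

*Proof.* Define
$$r_{i+1}=r_i^{1+\alpha},\qquad K_i=r_i^{-4\alpha},\qquad L_i=r_i^{-\beta/10},$$
and consider only indices with $r_i\ge\varepsilon$. Since $\log\log K_i\le2\Lambda$, we can choose $\alpha=\Lambda^{-C}$ so that $L_i\ge K_i^*$.

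Next choose $r_0=1/M^*$ so small that $r_0^{-\alpha}$ exceeds the losses in one application of Proposition 5 and Lemma 3 below. Those losses do not depend on $r_0$. At scales $r\ge r_0$ the required inequality is trivial, so we may assume $r_0\ge\varepsilon$.

**Controlling the oscillation.** We show by induction, deleting measure $O(M^{-3})$ at each step, that
$$\mathcal N_{B_ir_i}(u_j;\phi_j(E)\cap I)\le2M^6\qquad\text{whenever }|I|=r_i. \tag{6.1}$$
Here $B_0=2M/r_0$ and $B_i\le B_{i+1}\le M^*B_i$. The case $i=0$ is trivial.

Assume (6.1) up to index $i$. Let $Q$ be a cube of side $R=L_ir_i$ containing a point $x\in E$, and put $b_j=a_j(x)$. Then
$$G_Q=G-\sum_j(a_j-b_j)\,u_j\circ\phi_j.$$
On $\phi_j(E\cap Q)$, the function $u_j$ has $O(M^6)$ values at precision $B_iR^{1/2}$. To see this, use (6.1) at the last scale $r_{i'}\ge R$, which satisfies $r_{i'}\le R^{1/2}$. If there is no such scale, use $2M=B_0r_0\le B_iR$.

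Taylor expanding the $a_j$, we find that $E\cap Q$ splits into $M^C$ pieces on which $G_Q$ is affine, with slopes $O(M)$, up to an error
$$O(MR^{1+\beta}+B_iR^{3/2})\le B_ir_i/K_i.$$
So Proposition 5 applies, with $M^C$ in place of $M$ and $\rho=B_ir_i$. It gives, whenever $|I|=r_i$:
$$u_j\text{ is }(M^*,B_ir_i^{1+4\alpha})\text{-affine on }\phi_j(E)\cap I,\text{ with slopes at most }M^*B_i. \tag{6.2}$$

Suppose $r_{i+1}\ge\varepsilon$. By (6.2), for any $r'\in[r_{i+1},r_i]$, the function $u_j$ has at most $N=M^*$ values at precision $B_ir'$ on intervals of length $r'$. Take $r'=N^*r_{i+1}$, which is at most $r_i$ by the choice of $r_0$. On a cube of side $2r'$, freezing the coefficients changes $G$ by $O(Mr')$. The frozen sum therefore has $O(M)$ values at precision $B_ir'$. Lemma 3, with $\tau=M^{-6}$ and $s=r_{i+1}$, now gives (6.1) at index $i+1$, with $B_{i+1}=N^*B_i$.

There are $O(\Lambda/\alpha)$ steps, so all $B_i$ are at most $M^*$.

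**Comparing slopes.** Fix the splitting (6.2) on each $r_i$-cell, and let $\mu_i(y)$ be the slope of the piece containing $y$. The common refinement of levels $i$ and $i+1$ has at most $M^*$ pieces in each $r_{i+1}$-cell. Delete the preimages of the pieces of measure less than $r_{i+1}/M^*$. With a large enough exponent, this costs $O(M^{-3})$ by (2.1). On the remaining pieces,
$$|\mu_i-\mu_{i+1}|\le M^*r_i^{1+4\alpha}/r_{i+1}=M^*r_i^{3\alpha}.$$

Let $u_j'$ be the slope at the last level. Then $|u_j'-\mu_i|\le M^*r_i^{3\alpha}$. For $y,z$ in the same piece at level $i$,
$$|u_j(z)-u_j(y)-u_j'(y)(z-y)|\le M^*r_i^{1+3\alpha}\le M^*r_{i+1}^{1+\alpha}.$$
This covers all scales in $[r_{i+1},r_i]$. The total deleted measure is less than $1/M$. ∎

### Proof of (S)

We return to the web $\phi_1,\dots,\phi_k$. After covering $X$ by finitely many smaller sets, we may assume that for $i=1$ and $i=k$ there is a smooth vector field $Z_i$ with $Z_i\phi_i=0$ and $Z_i\phi_j\ne0$ for all $j\ne i$.

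Let $\varepsilon=M^{-\Lambda^q}$, where $q$ is a large constant. Suppose that the set $E$ in (S) has measure greater than $1/M$. Put $u_{j,1}=u_j$. For $m=1,\dots,m_0$ we construct functions $u_{j,m}$ bounded by $M^*$, deleting measure $O(M^{-2})$ from $E$ at each step, so that:

- $|D^l|\le\varepsilon_m^2$ on $E$ for $l\le m$, where $D^l$ is evaluated at $\xi_{j,l'}=u_{j,l'}(\phi_j(x))$;
- for $l<m$, the function $u_{j,l}$ is $(M^*,\beta_m,\varepsilon_m)$-differentiable on $\phi_j(E)$, with derivative $u_{j,l+1}$.

Here $\beta_m\ge\Lambda^{-C}$ and $\varepsilon\le\varepsilon_m\le\varepsilon^{\Lambda^{-C}}$. All exponents $C$, including those in $M^*$, are independent of $q$. For $m=1$ take $\varepsilon_1=\varepsilon^{1/2}$ and $\beta_1=1$.

Given stage $m$, evaluate $D^m$ on $(Z_i,\dots,Z_i)$. This expresses
$$\sum_{j\ne i}(Z_i\phi_j)^m\,u_{j,m}\circ\phi_j$$
as a combination, with smooth coefficients, of the $u_{j,l}\circ\phi_j$ with $l<m$, plus $O(\varepsilon_m^2)$. So this sum is $(M^*,\beta_m,\varepsilon_m)$-differentiable.

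The subweb omitting $\phi_i$ satisfies (I). Apply Proposition 7, with $M^*$ in place of $M$, for $i=1$ and $i=k$. It shows that every $u_{j,m}$ is $(M^*,\beta_{m+1},\varepsilon_m)$-differentiable, for some $\beta_{m+1}\le\beta_m$. Let $u_{j,m+1}$ be a derivative that it provides.

The components of $D^m$ are now differentiable, and by the chain and product rules their derivatives are the components of $D^{m+1}$. After a further deletion, Lemma 6 gives
$$|D^{m+1}|\le M^*\varepsilon_m^{\beta_{m+1}}\le\varepsilon_{m+1}^2,\qquad\text{where }\varepsilon_{m+1}=\varepsilon_m^{\beta_{m+1}/3},$$
provided $q$ is large enough. This completes the step.

At stage $m_0$ the set $E$ is still nonempty. On it, Lemma 2 gives $\max_j|u_j\circ\phi_j|\lesssim\varepsilon_{m_0}^2$, which contradicts the lower bound $1/10$. This proves (S). By Section 3, Theorem 1 follows. ∎

## 7. Proofs of Theorem A and its corollaries

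**Theorem A.** Normalize $|f_j|\le1$ and let $F=\prod_jf_j\circ\phi_j$. Take $r=1/M$ and $s=r/M^*$. Then $\int F\chi=\int(\mathcal A_rF)\chi+O(1/M)$. Bohr's inequality gives $\mathsf E_sf_i=O(1/(s\lambda))$. By (I), $|\int F\chi|\lesssim1/M$ whenever $\lambda\ge M^*$. Choose $\log M=\log\lambda/(\log\log\lambda)^C$. ∎

**Corollary B.** Lemma 2 and Theorem A show that (1) implies (2).

Assume (2). Replacing every $f_j^{(\nu)}$ by $S_\lambda f_j^{(\nu)}$ changes the form by an amount that tends to $0$ as $\lambda\to\infty$, uniformly in $\nu$. For fixed $\lambda$, the functions $S_\lambda f_j^{(\nu)}$ converge pointwise and boundedly to $S_\lambda f_j$. This gives (3).

Finally, suppose there is an abelian relation. On a small ball we may assume $g_1'\ne0$. Take $f_j^{(\nu)}=e^{i\nu g_j}$ on the image of that ball and $0$ elsewhere. Along a subsequence all these functions converge weak-star, and $f_1^{(\nu)}$ converges to $0$. Their product equals $1$ on the ball, so (3) fails. ∎

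**Corollary C.** Put $\gamma_0=0$. By the proof of Lemma 2, the germs at a point of complex abelian relations form a finite-dimensional space modulo constants. This space is invariant under $\partial_x$. If it is nonzero, it contains an eigenvector, for which $g_j'(y)=c_je^{\zeta y}$. The case $\zeta=0$ violates (a), and the case $\zeta\ne0$ violates (b). Conversely, a failure of (a) or (b) gives a relation with linear or exponential $g_j$, and we take real or imaginary parts.

For the inequality, restrict $x$ to a unit interval and insert $1-S_\lambda$ in front of $f_i$. Theorem A gives a bound with decay on $(L^\infty)^n$. Pairwise independence of the gradients gives a bound without decay with any two functions in $L^1$ and the rest in $L^\infty$, and hence on $(L^{n/2})^n$. Interpolation gives decay on $(L^n)^n$. Now sum over unit intervals, using Hölder's inequality and the rapid decay of the kernel of $S_\lambda$.

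The last assertion follows from Borel's theorem: exponentials of entire functions with nonconstant pairwise differences are linearly independent. For real powers, first substitute $t=e^w$. ∎

## 8. Proof of Theorem D

The operator $\partial_{x_1}\partial_{y_2}-\partial_{x_2}\partial_{y_1}$ annihilates every smooth function of $a\pi_1+b\pi_2$, and it sends $P$ to $1$. So $P$ is nondegenerate.

We construct a measurable function that imitates the derivation $d/d\theta$. Related constructions are the sets with small $A+\theta A$ of Konyagin and Łaba [KL] and the bracket polynomial examples of Manners [M].

Let $n$ be large and $\varepsilon=2^{-n^2/2}$. The $(2^n+1)^{n+1}$ polynomials of degree at most $n$ with coefficients in $\{0,\dots,2^n\}$ take values at $\theta$ in an interval of length $C^n$. By the pigeonhole principle and transcendence, there is an integer polynomial $p(T)=\sum_{i\le n}p_iT^i$ with
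$$|p_i|\le2^n,\qquad0<|p(\theta)|\le\varepsilon.$$
Write $p(T)=(T-\theta)\sum_{i<n}q_iT^i+p(\theta)$. With $\{\cdot\}$ denoting the fractional part, define
$$D(y)=\sum_{i<n}q_i\Big\{\frac{\theta^iy}{p(\theta)}\Big\}.$$
The quantity $D(y+y')-D(y)-D(y')$ takes at most $2^n$ values. Moreover,
$$D(\theta y)-\theta D(y)=\sum_{i\le n}p_i\Big\{\frac{\theta^iy}{p(\theta)}\Big\}-p(\theta)\Big\{\frac y{p(\theta)}\Big\}=y+z(y)+O(\varepsilon),$$
where $z(y)$ is an integer with $|z(y)|\le|y|+(n+1)2^n$.

Write $\pi_j=(x_j,y_j)$ also for $j=3,4$. By pigeonholing, there are constants $e_3,e_4$ and a set $E\subset\operatorname{supp}\chi$ with $\int_E\chi\ge C^{-n}$ on which
$$D(y_3)-e_3=D(y_1)+D(y_2),\qquad D(y_4)-e_4=D(y_1)+\theta D(y_2)+y_2+O(\varepsilon).$$
For all real $d_1,d_2$ we have the identity
$$x_4(d_1+\theta d_2)-\theta x_3(d_1+d_2)+(\theta-1)x_1d_1+(\theta-\theta^2)x_2d_2=0.$$
Take $d_i=D(y_i)$. Since $x_4y_2=P+\theta x_2y_2$, we obtain on $E$
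$$P=(\theta-1)x_1D(y_1)+x_2\big[(\theta-\theta^2)D(y_2)-\theta y_2\big]-\theta x_3\big[D(y_3)-e_3\big]+x_4\big[D(y_4)-e_4\big]+O(\varepsilon).$$
Thus there are measurable $g_j$ such that $\Theta=P-\sum_jg_j\circ\pi_j$ is $O(\varepsilon)$ on $E$.

Put $I(\lambda)=\int e^{i\lambda\Theta}\chi$. This is the integral in Theorem D with $f_j=e^{-i\lambda g_j}$. Majorizing the indicator of $\{|\Theta|\le C\varepsilon\}$ by a multiple of a Fejér kernel gives
$$C^{-n}\lesssim\varepsilon\int_0^{1/\varepsilon}|I(\lambda)|\,d\lambda.$$
The range $\lambda\le\varepsilon^{-1/2}$ contributes only $O(\varepsilon^{1/2})$. So some $\lambda\ge2^{n^2/4}$ satisfies $|I(\lambda)|\ge C^{-n}\ge\exp(-C'\sqrt{\log\lambda})$. ∎

The same example shows that the sublevel sets $\{|P-\sum_jg_j\circ\pi_j|<\varepsilon\}$ obey no uniform power bound. Such a bound was asserted in the 2003 arXiv version of [CLTT]; see [C3] for later work on that problem.
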